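\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ri}{\mathrm i}
\newcommand{\re}{\mathrm e}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}

\title{The peaks of the cut-off resolvent measure the trapped set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

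\begin{abstract}
Thin hyperbolic trapping costs the Helmholtz solution operator only a
logarithm of the frequency $k$. This paper concerns the converse problem of
what such a bound forces the rays to do.

We prove a Weyl law for the peaks of the solution operator outside an arbitrary
smooth Dirichlet obstacle. The part of the local density of states carried by
peaks higher than any fixed multiple of $\log k$ is asymptotic to the
phase-space volume of the trapped set. No assumption is made on the dynamics.
Consequently, a trapped set of positive measure rules out the logarithmic
resolvent estimate, polynomial resolvent estimates in strips, and exponential
local energy decay with any finite loss of derivatives.

We also show that the logarithmic estimate implies a Poincar\'e inequality for
the billiard flow. For planar obstacles with transversal trapping we deduce
that the rays escape exponentially fast.

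\medskip\noindent
\textbf{Keywords.} Helmholtz equation, high frequency, trapping, resolvent,
Weyl law, local energy decay, Ehrenfest time, escape rate.
\end{abstract}

\section{Introduction}

\subsection{Motivation: what a bound on the solution operator says about the rays}

Let $\cO\subset\R^n$, $n\ge2$, be a bounded open set with $C^\infty$ boundary
and connected exterior $\Omega:=\R^n\setminus\overline\cO$. Let $P=-\Delta$ be
the Dirichlet Laplacian on $\Omega$, and let $R(k)=(P-k^2)^{-1}$ be its
outgoing resolvent. We fix a ball $B_{R_0}\supset\overline\cO$ and a function
$\chi\in C_c^\infty(\R^n;[0,1])$ that equals one near $\overline{B_{R_0}}$.

Let $\varphi_t$ be the unit-speed billiard flow. A point
$z=(x,\omega)\in\overline\Omega\times S^{n-1}$ is \emph{regular} if its ray is
defined for all time, meets $\partial\Omega$ only transversally, and has
finitely many reflections in each bounded time interval. Almost every point is
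regular, and $\varphi_t$ preserves the Liouville measure
$\mathrm dx\rd\omega$, denoted by $|\cdot|$; see \cite[Chapter 6]{CFS}. Put
\[
K_t:=\big\{z\text{ regular}:\ \varphi_sz\text{ lies over }B_{R_0}
\text{ for }|s|\le t\big\},\qquad K:=\bigcap_{t>0}K_t .
\]
The set $K$ is the \emph{trapped set}. The decay of $|K_t|$ measures how
quickly rays escape.

For a nontrapping obstacle, $\|\chi R(k)\chi\|\le C/k$ \cite{MS,Vai}. For a
general one this norm grows at most exponentially \cite{Bu98}, and Lafontaine,
Spence and Wunsch \cite{LSW} proved that it is $O(k^{5n/2+\eps})$ outside a set
of frequencies of small measure. The best bound that one expects for all
frequencies under trapping is
\begin{equation}\label{eq:logloss}
\|\chi R(k)\chi\|_{L^2\to L^2}\le C\,\frac{\log k}{k}\qquad\text{for }k\ge k_0 .
\end{equation}
It holds outside several strictly convex bodies under Ikawa's conditions
\cite{Ik88,Bu04}; see \cite{NZ} for general hyperbolic trapped sets under a
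pressure condition. In the plane, Vacossin \cite{Vac}, building on
Bourgain--Dyatlov \cite{BD}, removed the pressure condition. In these results
\eqref{eq:logloss} comes with a polynomial bound in a strip around the real
axis. In odd dimensions such a bound gives exponential decay of local energy,
with a loss of derivatives.

Less is known in the opposite direction. Lax and Phillips \cite{LP} conjectured
that trapping always produces resonances converging to the real axis, which
would exclude exponential decay. Ikawa's two convex obstacles \cite{Ik82} show
that this is false. Ralston \cite{Ra} proved that trapping excludes uniform
decay \emph{without} loss of derivatives, and Bony, Burq and Ramond \cite{BBR}
proved, for potentials, that a logarithm is always lost. The arguments known to
us that exclude \eqref{eq:logloss} itself need rays that are stable, or at
least have arbitrarily small Lyapunov exponents. They do not apply to a chaotic
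trapped set, however large.

We therefore ask: \emph{how large can the trapped set be, and how slowly can
rays escape, if the resolvent loses only a logarithm?}

\subsection{Statement of the main result}

The local density of states at frequency $\lambda>0$ is the trace of the
nonnegative operator
\[
Q(\lambda):=\frac{2\lambda}{\pi}\,\Imag\big(\chi R(\lambda)\chi\big).
\]
Let $q_1(\lambda)\ge q_2(\lambda)\ge\dots$ be the eigenvalues of $Q(\lambda)$.
They are bounded at high frequency for a nontrapping obstacle, so large
eigenvalues are peaks caused by trapping.

\begin{theorem}[Weyl law for the peaks of the resolvent]\label{thm:weyl}
Suppose that $A(k)\to\infty$ and $A(k)=O(\log k)$ as $k\to\infty$. Then
\begin{equation}\label{eq:weyl}
\int_0^k\ \sum_{j\,:\,q_j(\lambda)>A(k)}q_j(\lambda)\rd\lambda
=\frac{|K|}{n(2\pi)^n}\,k^n+o(k^n).
\end{equation}
\end{theorem}

Thus the total area under the high peaks is the Weyl count of the trapped set.
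Some comments are in order.

\begin{enumerate}
\item It matters that $A(k)=M\log k$ is allowed for \emph{every} $M$. A peak of
height $A$ corresponds to a wave that lives for a time comparable to $A$. On a
chaotic set, waves are known to follow rays only up to the Ehrenfest time,
which is a fixed multiple of $\log k$. Lifetimes of that size are compatible
with \eqref{eq:logloss}.

\item The proof does not follow individual waves for long times. It has three
ingredients: (i) a function close to $1_K$, with Lipschitz constant $1/\delta$,
whose derivative along the flow is $o(1/|\log\delta|)$ in $L^1$
(Proposition~\ref{prop:flux}); (ii) an Egorov estimate in trace norm over one
very short time step (Proposition~\ref{prop:egorov}); and (iii) Kato's
smoothing argument \cite{Ka}, which is also how \cite{BBR} pass from lifetimes
to the resolvent. The function in (i) is built from chains with small total
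jump, as in Easton \cite{Ea} and Fathi--Pageault \cite{FP}. Egorov theorems
for billiards over fixed times are classical; see, e.g., \cite{ZZ}.

\item The closest earlier results are of two kinds. Petkov--Zworski \cite{PZ}
and Stefanov \cite{St03} bound the number of resonances near the real axis from
above by the volume of the trapped set. Dyatlov--Galkowski \cite{DG} obtain
finer upper bounds, on manifolds without boundary, from the volume of $K_t$ at
the Ehrenfest time. Lower bounds of order $k^n$ come from very accurate
quasimodes \cite{TZ,St99}, for instance those on KAM tori \cite{Po}. The main
novelty in \eqref{eq:weyl} is a lower bound, with the full constant $|K|$, that
needs no such structure.

\item The peaks whose total width is bounded in \cite{LSW} enter
\eqref{eq:weyl} through their area. If $|K|=0$, then \eqref{eq:weyl} gives
$\int_0^k\|Q(\lambda)\|\rd\lambda=o(k^n)$. Hence
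$\|\Imag\chi R(k)\chi\|=o(k^{n-2})$ outside a set of density zero.

\item We do not prove that $|K|>0$ forces resonances to converge to the real
axis. Corollary~\ref{cor:main} below establishes, for such obstacles, the
failure of exponential decay predicted by Lax and Phillips. It leaves open the
possibility of a resonance-free strip in which the resolvent grows faster than
every power of $k$.
\end{enumerate}

\subsection{Applications to decay of waves and escape of rays}

We say that \emph{waves decay exponentially with finite loss} if for every
$R>0$ there are $C,c,s>0$ such that
\begin{equation}\label{eq:decay}
\|\cos(t\sqrt P)v\|_{L^2(\Omega\cap B_R)}\le C\re^{-c|t|}\|(1+P)^sv\|_{L^2(\Omega)}
\end{equation}
for all $t$ and all $v$ in the domain of $P^s$ that are supported in $B_R$.

\begin{corollary}[Exponential decay forces the trapped set to be null]\label{cor:main}
Each of the following conditions implies that
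\begin{equation}\label{eq:L}
\|Q(k)\|=O(\log k)\qquad\text{as }k\to\infty,
\end{equation}
and \eqref{eq:L} implies that $|K|=0$.
\begin{enumerate}
\item[(i)] The estimate \eqref{eq:logloss} holds.
\item[(ii)] For some $c,k_0,N>0$, the cut-off resolvent $\chi R(\lambda)\chi$ is
holomorphic with norm at most $|\lambda|^N$ in
$\{\Real\lambda\ge k_0,\ |\Imag\lambda|\le c\}$.
\item[(iii)] Waves decay exponentially with finite loss.
\end{enumerate}
\end{corollary}

The same method gives quantitative information. Let $\cM$ be
$\overline\Omega\times S^{n-1}$ with each boundary point identified with its
reflection, and let $d$ be the quotient length metric. A function
$f:\cM\to[0,1]$ is \emph{$\delta$-admissible} if it is $\delta^{-1}$-Lipschitz
and vanishes for $|x|\ge R_0$. Write $Xf:=\omega\cdot\nabla_xf$.

\begin{theorem}[A logarithmic Poincar\'e inequality for the billiard flow]\label{thm:poincare}
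If \eqref{eq:L} holds, then there is $C_P>0$ such that, for all
$0<\delta\le1/2$ and all $\delta$-admissible $f$,
\begin{equation}\label{eq:poincare}
\|f\|_{L^1}\le C_P\log(1/\delta)\,\big(\|Xf\|_{L^1}+\delta\big).
\end{equation}
\end{theorem}

We call the trapping \emph{transversal} if, for some $t$, the closure of $K_t$
contains no point $(x,\omega)$ with $x\in\partial\Omega$ and $\omega$ tangent
to $\partial\Omega$. No convexity or hyperbolicity is involved in this
condition. Under it, $K_\partial:=K\cap\{x\in\partial\Omega\}$ is compact and
the billiard map $g$ is smooth near $K_\partial$; see \S\ref{sec:escape}.

\begin{theorem}[A logarithmic loss forces rays to escape quickly]\label{thm:escape}
Assume that the trapping is transversal and that \eqref{eq:L} holds. Then there
are $C,\gamma>0$ with the following properties.
\begin{enumerate}
\item[(i)] $|K_t|\le Ct^{-\gamma}$ for $t\ge1$.
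\item[(ii)] Every $g$-invariant probability measure on $K_\partial$ has top
Lyapunov exponent at least $\gamma$.
\item[(iii)] If $n=2$, or if $K_\partial$ is totally disconnected, then
$|K_t|\le C\re^{-\gamma t}$ for $t\ge1$.
\end{enumerate}
\end{theorem}

In the plane this is a partial converse to \cite{Vac}: the resolvent estimate
forces positive Lyapunov exponents and a positive escape rate. Part (ii) is
close to the Gaussian-beam lower bounds of Dyatlov--Waters \cite{DW}. The proof
of (iii) uses Yomdin's reparametrisations \cite{Yo} in the spirit of Burguet
\cite{Bur} and Buzzi--Crovisier--Sarig \cite{BCS}, organised as a stationary
process of magnifications as in Furstenberg \cite{Fu}. We do not know whether
(iii) holds for every obstacle when $n\ge3$, and we do not claim that (i)--(iii)
imply \eqref{eq:L}.

\section{Recap of the spectral theory and of the billiard flow}

\subsection{The spectral representation}

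We use three known facts.

\begin{enumerate}
\item[(S1)] Distorted plane waves define a unitary map
$\cF:L^2(\Omega)\to L^2((0,\infty);L^2(S^{n-1}))$ that turns $\sqrt P$ into
multiplication by $\lambda$. For real $\chi_1\in C_c^\infty(\R^n)$ we have
$(\cF\chi_1v)(\lambda)=J_{\chi_1}(\lambda)v$, where $J_{\chi_1}(\lambda)$ is
Hilbert--Schmidt and continuous in $\lambda>0$, and
$J_{\chi_1}^*J_{\chi_1}=(2\lambda/\pi)\Imag(\chi_1R(\lambda)\chi_1)$; see
\cite[Chapter 9]{Ta} or \cite[\S4.4]{DZ}.
\item[(S2)] For measurable $Y\subset\Omega$,
$\tr\big(1_Y1_{[0,k]}(\sqrt P)1_Y\big)\le Ck^n\operatorname{vol}(Y)$. This holds
because the Dirichlet heat kernel at time $k^{-2}$ is bounded by the free one.
\item[(S3)] (Cardoso--Vodev \cite[Theorem 1.1]{CV}.) There is $R_1$ such that
$\|\chi_1R(\lambda)\chi_1\|=O(1/\lambda)$ as $\lambda\to\infty$ for every
$\chi_1\in C_c^\infty(\{|x|>R_1\})$.
\end{enumerate}

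Throughout, $h:=1/k$ and $U(t):=\re^{-\ri thP/2}$. Given $A>0$ and $0<a<1$, let
$\Pi(\lambda)$ be the spectral projection of $J_\chi(\lambda)J_\chi(\lambda)^*$
for the interval $(A,\infty)$. Define
\begin{equation}\label{eq:proj}
\begin{gathered}
\Pi:=\cF^*1_{(0,k]}(\lambda)\Pi(\lambda)\cF,\qquad
\Pi':=\cF^*1_{[ak,k]}(\lambda)\big(1-\Pi(\lambda)\big)\cF,\\
E:=1_{[ak,k]}(\sqrt P).
\end{gathered}
\end{equation}
These orthogonal projections commute with $P$, and $E\le\Pi+\Pi'$. When
$A=A(k)$, the left-hand side of \eqref{eq:weyl} equals $\tr(\chi\Pi\chi)$. Since
$\|J_\chi(\lambda)^*(1-\Pi(\lambda))\|^2\le A$, Plancherel's theorem in the
variable $h\lambda^2/2$ gives
\begin{equation}\label{eq:kato}
\int_\R\|\chi U(t)\Pi'v\|^2\rd t
=2\pi\int_{ak}^k\big\|J_\chi^*(1-\Pi(\lambda))\cF v(\lambda)\big\|^2\frac{\mathrm d\lambda}{h\lambda}
\le\frac{2\pi A}{a}\|v\|^2 .
\end{equation}

\subsection{Stability of the billiard flow}

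Extend the unit normal $\nu$ pointing into $\Omega$ to a smooth, compactly
supported vector field, and set
\[
\varrho(x,\omega):=c_0\min\big\{1,\ \dist(x,\partial\Omega)+|\omega\cdot\nu(x)|\big\},
\qquad W:=\varrho^{-3/2}.
\]
Here $c_0\in(0,1]$ is chosen so that $\varrho$ is $1$-Lipschitz on $\cM$. For
small $r$ we have $|\{\varrho<r\}|\le Cr^2$, so $W$ is locally integrable. Rays
are $1$-Lipschitz curves in $\cM$. Hence, for compactly supported Lipschitz $f$,
\begin{equation}\label{eq:FTC}
f\circ\varphi_t-f=\int_0^t(Xf)\circ\varphi_s\rd s\qquad\text{in }L^1 .
\end{equation}

\begin{lemma}[Lipschitz bound along a regular ray]\label{lem:stab}
There is $C_1>0$ with the following property. Let $z$ be regular, let $N>0$,
and put
\[
\Lambda:=\exp\Big(C_1\int_{-N-1}^{N+1}W(\varphi_tz)\rd t\Big).
\]
If $|s|,|s'|\le N$, then $\varphi_{s'-s}$ is defined and $\Lambda$-Lipschitz on
the ball of radius $1/\Lambda$ about $\varphi_sz$.
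\end{lemma}

\begin{proof}
Let $r:=\varrho(z')>0$ and $|t|\le r/C_0$, with $C_0\ge16$ large. A ray that
starts in the ball $B(z',r/4)$ satisfies $\varrho\ge r/2$ up to time $t$. It can
therefore meet the boundary only with $|\omega\cdot\nu|\ge r/2$. The flights
next to such a reflection have length at least $cr$, so there is at most one
reflection. The time of reflection has gradient $O(1/r)$, by the implicit
function theorem. Thus $\varphi_t$ is continuous on this ball, and smooth on
each side of the hypersurfaces where the initial or final point is on the
boundary. It expands lengths by at most $C_0/r$ if $C_0$ is large. Since $d$ is
a length metric, $\varphi_t$ is $(C_0/r)$-Lipschitz on $B(z',r/16)$.

Now go from $s_0=s$ to $s'$ in steps $|s_{j+1}-s_j|=r_j/C_0$, where
$r_j:=\varrho(\varphi_{s_j}z)$, shortening the last step if necessary. On a full
step $\varrho\le2r_j$, so the integral of $W$ over it is at least
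$cr_j^{-1/2}\ge C_1^{-1}\log(C_0/r_j)$. Therefore
$\prod_j(C_0/r_j)\le\Lambda$. By induction, at time $s_j$ the image of the ball
of radius $1/\Lambda$ lies within
$\Lambda^{-1}\prod_{i<j}(C_0/r_i)\le r_j/16$ of $\varphi_{s_j}z$. The one-step
bounds can thus be composed.
\end{proof}

Let $\Gamma$ be the set of regular points whose rays stay over $B_{R_0}$ for all
$t\ge0$. Then $K\subset\Gamma$ and $\varphi_t\Gamma\subset K_t$, so
\begin{equation}\label{eq:Gamma}
|\Gamma\setminus K|=0 .
\end{equation}
In particular, almost every ray outside $K$ tends to infinity as $t\to+\infty$.

\section{Almost-invariant Lipschitz functions}

\begin{lemma}[A cut-off adapted to the flow]\label{lem:cutoff}
There are $c_1,\delta_1,N_1>0$ such that, for $\delta\le\delta_1$ and
$N\ge N_1$, there is a $\delta$-admissible $f$ with the following properties.
\begin{enumerate}
\item[(a)] $|Xf|\le1/N$ almost everywhere, and $f=0$ almost everywhere outside $K_N$.
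\item[(b)] $f(z)=1$ whenever $z\in K_{3N}$ and
$\int_{-3N}^{3N}W(\varphi_tz)\rd t\le c_1\log(1/\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{chain} from $z\in\cM$ consists of regular points $z_1,\dots,z_m$, with
$m\ge0$, times $t_1,\dots,t_m\in\R$, and a final point $z_{m+1}$ lying over
$\{|x|\ge R_0\}$. Its \emph{jumps} are $d(z,z_1)$ and
$d(\varphi_{t_i}z_i,z_{i+1})$ for $1\le i\le m$. Let
\[
\ell(z):=\inf_{\text{chains}}\Big(\frac{\text{sum of the jumps}}{\delta}
+\frac1N\sum_i|t_i|\Big),\qquad f:=\min\{1,(\ell-1)_+\}.
\]
Then $\ell$ is $\delta^{-1}$-Lipschitz and vanishes for $|x|\ge R_0$. For
regular $z$ we have $|\ell(\varphi_tz)-\ell(z)|\le|t|/N$. Hence $f$ is
$\delta$-admissible and (a) holds.

Let $z$ be as in (b), with $c_1:=1/(4C_1)$. The conclusion of
Lemma~\ref{lem:stab} then holds for $|s|,|s'|\le2N$ with
$\Lambda=\delta^{-1/4}$. Suppose that $\ell(z)<2$. Take a chain whose jumps sum
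to less than $2\delta$ and for which $\sum|t_i|<2N$, and put
$s_i:=t_1+\dots+t_{i-1}$. We claim that
\[
d(z_i,\varphi_{s_i}z)\le4\delta\Lambda^2,\qquad
d(\varphi_{-s_i}z_i,z)\le\Lambda\cdot(\text{sum of the first $i$ jumps}).
\]
This is clear for $i=1$. If it holds for $i$, then
$\varphi_{t_i}z_i=\varphi_{s_{i+1}}(\varphi_{-s_i}z_i)$ is within
$2\delta\Lambda^2$ of $\varphi_{s_{i+1}}z$. So $z_{i+1}$ is within
$4\delta\Lambda^2$ of that point, and $4\delta\Lambda^2<1/\Lambda$ for small
$\delta$. Applying $\varphi_{-s_{i+1}}$ to $\varphi_{t_i}z_i$ and $z_{i+1}$
gives the second inequality for $i+1$.

If $N>2R_0$, the ray of $z$ reflects both before time $-2N$ and after time $2N$.
Between these times it lies over the convex hull of $\overline\cO$, which is a
compact subset of $B_{R_0}$. The claim puts $z_{m+1}$ within $4\delta^{1/2}$ of
this part of the ray. For small $\delta$ this is impossible, so $f(z)=1$.
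\end{proof}

\begin{proposition}[The flux out of the trapped set is less than logarithmic]\label{prop:flux}
There are $\delta$-admissible functions $f_\delta$ such that
\[
\|f_\delta-1_K\|_{L^1}\to0\quad\text{and}\quad
\log(1/\delta)\,\|Xf_\delta\|_{L^1}\to0\qquad\text{as }\delta\to0 .
\]
\end{proposition}

\begin{proof}
Fix a small $\kappa>0$, and take $f$ from Lemma~\ref{lem:cutoff} with
$N=\kappa\log(1/\delta)$. Let $Z$ be the set of $z\in K$ for which the
inequality in (b) fails, and let $M:=c_1/(12\kappa)$. For $z\in Z$,
\[
\int_{-3N}^{3N}(W1_{W>M})(\varphi_tz)\rd t\ge\frac{c_1}{2}\log(1/\delta).
\]
Integrating over $Z$ and using the invariance of the measure, we obtain
\[
|Z|\le\kappa\,\eps(\kappa),\qquad\text{where}\quad
\eps(\kappa):=\frac{12}{c_1}\int_KW1_{W>M}\to0\quad\text{as }\kappa\to0 .
\]
Outside $Z\cup(K_N\setminus K)$ we have $f=1_K$ almost everywhere. Moreover,
$Xf=0$ almost everywhere on $\{f=0\}\cup\{f=1\}$, and $|K_N\setminus K|\to0$ as
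$\delta\to0$. Therefore
\[
\limsup_{\delta\to0}\|f-1_K\|_{L^1}\le\kappa\,\eps(\kappa),\qquad
\limsup_{\delta\to0}\ \log(1/\delta)\|Xf\|_{L^1}\le\eps(\kappa).
\]
Now let $\kappa\to0$ sufficiently slowly as $\delta\to0$.
\end{proof}

\section{From almost-invariant functions to peaks of the resolvent (including
the proof of Theorem~\ref{thm:weyl})}

\subsection{Wave packets}

Put $w:=h^{2/3}$ and $\delta:=h^{1/9}$. Fix a real radial
$\psi\in C_c^\infty(B_1)$ with $\|\psi\|_{L^2}=1$. For $z=(y,\xi)\in\R^{2n}$ let
\[
\phi_z(x):=w^{-n/2}\,\psi\Big(\frac{x-y}{w}\Big)\re^{\ri\xi\cdot(x-y)/h}.
\]
We restrict $\phi_z$ to $\Omega$, and define operators on $L^2(\Omega)$ by
\[
p_z:=\langle\,\cdot\,,\phi_z\rangle\phi_z,\qquad
\Op(F):=(2\pi h)^{-n}\int F(z)\,p_z\rd z .
\]
By Plancherel's theorem, if $F$ depends only on $y$ then $\Op(F)$ is
multiplication by $F*w^{-n}\psi(\cdot/w)^2$. In particular $\Op(1)=I$, so
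$0\le F\le1$ implies $0\le\Op(F)\le I$. We write $\tr_*$ and $\|\cdot\|_*$ for
$(2\pi h)^n$ times the trace and the trace norm; thus
$\|\Op(F)\|_*\le\|F\|_{L^1}$. Direct differentiation gives, for every $N$,
\begin{equation}\label{eq:energy}
\|(h^2P-|\xi|^2)^N\phi_z\|\le C_N\big(h^{1/3}(1+|\xi|)\big)^N
\qquad\text{if }\dist(y,\cO)>w .
\end{equation}

Fix $\beta\in C_c^\infty((a,1);[0,1])$. Given a $\delta$-admissible $f$, set
\begin{equation}\label{eq:F}
F(y,\xi):=1_\Omega(y)\,f(y,\xi/|\xi|)\,\beta(|\xi|),\qquad\cT:=\Op(F).
\end{equation}
Constants below may depend on $\beta$, but not on $f$ or $h$. For small $h$ we
have $\cT=\chi\cT\chi$, and hence $0\le\cT\le\chi^2$. Moreover,
\begin{equation}\label{eq:traces}
\tr_*\cT^2=\int F^2+O(\delta),\qquad\|(I-E)\cT\|_*=O(\delta).
\end{equation}
Indeed, the points with $\dist(y,\cO)\le2w$ contribute $O(w)$ to both
quantities. At any other point, $\langle\cT\phi_z,\phi_z\rangle$ is an average
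of $F(y',\xi')$ over $|y'-y|\le2w$ in which the mean of $|\xi'-\xi|$ is
$O(h/w)$. It therefore equals $F(z)+O(\delta)$, which gives the first formula.
The second follows from \eqref{eq:energy}.

Let $\Phi_t$ be the billiard flow on $\Omega\times\R^n$ with velocity $\xi$. The
next result is proved in Appendix~\ref{app:egorov}. It does not involve $\chi$,
and holds for any value of $R_0$.

\begin{proposition}[Egorov estimate over one short step]\label{prop:egorov}
For $F$ as in \eqref{eq:F}, small $h$, and $h^{5/9}\le\tau\le2h^{5/9}$,
\[
\big\|U(\tau)\Op(F)U(\tau)^*-\Op(F\circ\Phi_{-\tau})\big\|_*\le C\tau\delta .
\]
\end{proposition}

\begin{lemma}[Almost-invariant states avoid the range of $\Pi'$]\label{lem:key}
For small $h$ and all $t\ge1$,
\[
\tr_*(\Pi'\cT\Pi'\cT)\le\frac{2\pi A}{at}\,\|f\|_{L^1}
+2t\big(\|Xf\|_{L^1}+C\delta\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:FTC}, $\|F\circ\Phi_{-\tau}-F\|_{L^1}\le\tau\|Xf\|_{L^1}$. Every
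$s\ge1$ is an integer multiple of some $\tau$ allowed in
Proposition~\ref{prop:egorov}. The trace norm is invariant under unitary
conjugation, so the triangle inequality gives
\[
\|U(s)\cT U(s)^*-\cT\|_*\le s\big(\|Xf\|_{L^1}+C\delta\big).
\]
Let $\overline\cT:=t^{-1}\int_t^{2t}U(s)\cT U(s)^*\rd s$. Since $\cT\le\chi^2$,
the estimate \eqref{eq:kato} shows that
$0\le\Pi'\overline\cT\Pi'\le2\pi A/(at)$. Finally,
$\tr_*(\Pi'\cT\Pi'\cT)\le\tr_*(\Pi'\overline\cT\Pi'\cT)+\|\cT-\overline\cT\|_*$
and $\tr_*\cT\le\|f\|_{L^1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weyl}}

Take $A=A(k)$ in \eqref{eq:proj}. We must show that
$\tr_*(\chi\Pi\chi)\to|K|/n$.

\emph{The lower bound.} Use $f=f_\delta$ from Proposition~\ref{prop:flux}. Since
$\log(1/\delta)=\frac19\log k$, Lemma~\ref{lem:key} with $t=M\log k$ gives
$\limsup\tr_*(\Pi'\cT\Pi'\cT)\le C/M$ for every $M$. Hence
$\tr_*(\Pi'\cT\Pi'\cT)\to0$. By the Cauchy--Schwarz inequality,
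\[
\tr_*(\Pi'\cT^2)=\tr_*\big(\cT^{1/2}\Pi'\cT^{1/2}\,\cT\big)
\le\big(\tr_*(\Pi'\cT\Pi'\cT)\big)^{1/2}\big(\tr_*\cT^2\big)^{1/2}\to0 .
\]
Since $\chi^2\ge\cT\ge\cT^2$ and $\Pi\ge E-\Pi'$, it follows from
\eqref{eq:traces} that
\[
\tr_*(\chi\Pi\chi)\ge\tr_*(E\cT^2)-\tr_*(\Pi'\cT^2)
=|K|\int_0^1\beta(r)^2r^{n-1}\rd r+o(1).
\]
The left-hand side does not depend on $a$ or $\beta$. Letting $a\to0$ and
$\beta\to1$ gives $\liminf\tr_*(\chi\Pi\chi)\ge|K|/n$.

\emph{The upper bound.} Let $m_h(z):=\|\Pi\phi_z\|^2\in[0,1]$, so that
$\tr_*(\Pi\Op(F))=\int Fm_h$. For some $R$ we have
$\chi^2\le\Op(1_{|y|\le R})$, and hence
\[
\tr_*(\chi\Pi\chi)\le\int_{|y|\le R}m_h\rd z .
\]
By (S2), the points with $\dist(y,\cO)\le w$ contribute $O(w)$. By
\eqref{eq:energy} and dominated convergence, the other points with $|\xi|>1$
contribute $o(1)$. It is therefore enough to show that every weak-$*$ limit $m$
of $m_h$ in $L^\infty(\Omega\times\{|\xi|<1\})$ vanishes at almost every point
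with $(y,\xi/|\xi|)\notin K$.

First let $\chi_1$ be real and as in (S3). Then $\|J_{\chi_1}(\lambda)\|$ is
bounded for large $\lambda$. The rank of $\Pi(\lambda)$ is at most
$A^{-1}\tr Q(\lambda)$. Using (S2), we find
\[
\tr(\chi_1\Pi\chi_1)\le C+\frac CA\int_0^k\tr Q(\lambda)\rd\lambda
\le C+\frac{Ck^n}{A}=o(k^n).
\]
Thus $m=0$ for $|y|>R_1$.

Next fix a compactly supported Lipschitz function $f\ge0$ on $\cM$, and define
$F$ by \eqref{eq:F}. Since $\Pi$ commutes with $U(\tau)$,
Proposition~\ref{prop:egorov} gives
$\tau^{-1}\int m_h\,(F\circ\Phi_{-\tau}-F)=O(\delta)$. By \eqref{eq:FTC} the
difference quotient converges in $L^1$. Therefore
\begin{equation}\label{eq:inv}
\int m(y,\xi)\,|\xi|\,\beta(|\xi|)\,(Xf)(y,\xi/|\xi|)\rd y\rd\xi=0 .
\end{equation}
Let $z_0$ be a regular point such that $\varphi_{t_0}z_0$ lies over
$\{|x|>R_1\}$ for some $t_0>0$. Let $b\ge0$ be Lipschitz, positive at $z_0$, and
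supported sufficiently close to $z_0$. By Lemma~\ref{lem:stab}, the function
$f:=\int_0^{t_0}b\circ\varphi_{-s}\rd s$ is Lipschitz, and
$Xf=b-b\circ\varphi_{-t_0}$. The second term is supported where $m=0$. Since
$\beta$ is arbitrary, \eqref{eq:inv} shows that $m=0$ almost everywhere for
$(y,\xi/|\xi|)$ near $z_0$. By \eqref{eq:Gamma}, almost every point outside $K$
is such a $z_0$. \qed

\subsection{Proofs of Corollary~\ref{cor:main} and Theorem~\ref{thm:poincare}}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If \eqref{eq:L} holds, take $A(k)=M\log k$ with $M$ large. The left-hand side of
\eqref{eq:weyl} is then bounded, so $|K|=0$. Clearly (i) implies \eqref{eq:L}.

That (ii) implies (i) is a standard use of the maximum principle \cite{Bu04}.
Apply it to
\[
\re^{-(\lambda-k)^2}\,k^{-\ri(N+1)(\lambda-k)/c}\,\chi R(\lambda)\chi
\qquad\text{on}\quad[k/2,3k/2]+\ri[-c,1/\log k].
\]
This function is $O(1/k)$ on the bottom and on the vertical sides. On the top it
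is $O(\log k/k)$, because $\|R(\lambda)\|\le1/\Imag(\lambda^2)$ there.

Finally assume (iii). Let $\rho\ge0$ be an even Schwartz function with
$\rho(0)=1$ and with $\widehat\rho$ compactly supported. Put
$\rho_k(\lambda):=\rho(\lambda-k)+\rho(\lambda+k)$. For $\|u\|=1$, finite speed
of propagation shows that $v:=\rho_k(\sqrt P)\chi u$ is supported in a fixed
ball. Also $\|(1+P)^sv\|\le Ck^{2s}$. By \eqref{eq:decay},
\[
\Big|\int_0^\infty\cos(t\lambda)\rho_k(\lambda)\langle Q(\lambda)u,u\rangle\rd\lambda\Big|
=|\langle\cos(t\sqrt P)v,\chi u\rangle|\le C\min\{1,k^{2s}\re^{-c|t|}\}.
\]
Fourier inversion at $\lambda=k$ gives $\langle Q(k)u,u\rangle\le C\log k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Fix $a=1/2$ and $\beta\ne0$. By \eqref{eq:L}, if $A$ is a large multiple of
$\log k$ then $\Pi'=E$ for large $k$. Lemma~\ref{lem:key} and
\eqref{eq:traces}, with $t$ a large multiple of $A$, then give
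\begin{equation}\label{eq:nash}
\int f^2\le\frac14\int f+C\log(1/\delta)\big(\|Xf\|_{L^1}+\delta\big)
\end{equation}
for all small $\delta$ and all $\delta$-admissible $f$.

Given such an $f$, let $M:=\lfloor\log_2(1/\delta)\rfloor$ and
$v_m:=|\{f>2^{-m}\}|$. For $1\le m\le M$, the function
$f_m:=\min\{1,(2^mf-1)_+\}$ is $\delta^2$-admissible. Applying \eqref{eq:nash}
to it gives
\[
v_{m-1}\le\tfrac14v_m+C\log(1/\delta)\big(\|Xf_m\|_{L^1}+\delta\big).
\]
Multiply by $2^{-m}$ and sum. Since
$\sum_m2^{-m}\|Xf_m\|_{L^1}\le\|Xf\|_{L^1}$ and $v_M\le C$, we obtain
\[
\sum_{m<M}2^{-m}v_m\le C\log(1/\delta)\big(\|Xf\|_{L^1}+\delta\big).
\]
As $\int f\le2\sum_{m<M}2^{-m}v_m+C\delta$, this proves \eqref{eq:poincare} for
small $\delta$. For the other values of $\delta$, enlarge $C_P$.
\end{proof}

\section{Escape of rays under transversal trapping (proof of
Theorem~\ref{thm:escape})}\label{sec:escape}

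Transversality means that $\varrho\ge\varrho_0>0$ on some $K_{t_1}$. The flow is
continuous where $\varrho>0$. Hence, if $z_j\in K_{t_j}$ and $t_j\to\infty$,
every limit point of $(z_j)$ is regular and trapped. Thus $K$ is compact in
$\cM$, and each neighbourhood of $K$ contains $K_t$ for large $t$. We may assume
that $K\ne\emptyset$.

Let $\Sigma:=\{(x,\omega):x\in\partial\Omega,\ \omega\cdot\nu>0\}\subset\R^{2n}$,
and let $n':=2n-2$ be its dimension. Choose a small neighbourhood $\cU$ of
$K_\partial$ in $\Sigma$ such that $\varrho\ge\varrho_0/2$ on every flight
starting in $\overline\cU$. The lengths of these flights lie in an interval
$[l_0,2R_0]$ with $l_0>0$. Near $\overline\cU$ the map $g$ is a diffeomorphism
onto its image, and it preserves the smooth measure induced by Liouville
measure.

\subsection{Proofs of Parts (i) and (ii)}

\begin{proof}[Proof of Part (i)]
If $z\in K_{4N}$ and $N\ge t_1$, then $W(\varphi_tz)\le\varrho_0^{-3/2}$ for
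$|t|\le3N$. Apply Lemma~\ref{lem:cutoff} with $\delta=\re^{-CN}$ and $C$ large.
The resulting $f$ equals one on $K_{4N}$, so \eqref{eq:poincare} gives
\[
|K_{4N}|\le C'\big(|K_N|-|K_{4N}|\big)+C'\re^{-N}.
\]
Hence $|K_{4N}|\le\theta|K_N|+\re^{-N}$ for large $N$, with
$\theta=C'/(1+C')<1$. Iterating proves the claim.
\end{proof}

\begin{lemma}[Small balls are stretched in logarithmic time]\label{lem:stretch}
There is $C_2>0$ with the following property. Let $\mathbf B\subset\Sigma$ be a
ball of radius $\eta\le1/2$. If $g^i\mathbf B\subset\cU$ and
$\|Dg^i\|\le1/\eta$ on $\mathbf B$ for $0\le i\le T$, then
$T\le C_2\log(1/\eta)$.
\end{lemma}

\begin{proof}
Let $b:\Sigma\to[0,1]$ be a bump supported inside $\mathbf B$, with Lipschitz
constant $2/\eta$ and $\int b\ge c\eta^{n'}$. Let
$\zeta(s):=\max\{0,\min\{s,1-s\}\}$ and $N:=l_0T$. Set
\[
f(z):=\frac1T\sum_{s\,:\,\varphi_{-s}z\in\mathbf B}b(\varphi_{-s}z)\,\zeta(s/N).
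\]
At most $T$ terms are nonzero. Since $g$ preserves a smooth measure,
$\|(Dg^i)^{-1}\|\le C\eta^{1-n'}$ on $\mathbf B$. Each term, and hence $f$, is
therefore $C\eta^{-n'}$-Lipschitz. Furthermore, $f$ is supported over the convex
hull of $\overline\cO$, and
\[
\int f=\frac{N}{4T}\int b\ge c\eta^{n'},\qquad
\|Xf\|_{L^1}\le\frac1T\int b=\frac4N\int f .
\]
Apply \eqref{eq:poincare} with $\delta=c'\eta^{2n'}$, where $c'$ is so small
that $f$ is $\delta$-admissible and
$C_P\delta\log(1/\delta)\le\frac12\int f$. This gives
$N\le8C_P\log(1/\delta)$.
\end{proof}

\begin{proof}[Proof of Part (ii)]
Let $\mu$ be an invariant probability measure, and let
$\lambda'>\lim_pp^{-1}\int\log\|Dg^p\|\rd\mu$. The norms $\|Dg^p\|$ are bounded
below on $K_\partial$, by preservation of measure. We can therefore choose $p$
large, and then $\eta_0$ small, so that
\[
\Psi(z):=\log_+\sup_{B(z,\eta_0)}\|Dg^p\|\qquad\text{satisfies}\quad
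\int\Psi\rd\mu\le p\lambda' .
\]
For each $m$ there is then $z\in K_\partial$ with
$\sum_{j<m}\Psi(g^{jp}z)\le mp\lambda'$. Lemma~\ref{lem:stretch} applies to the
ball about $z$ with $T=mp$ and $\eta=c\,\re^{-T\lambda'}$, where $c$ is
independent of $m$. Letting $m\to\infty$ gives $\lambda'\ge1/C_2$.
\end{proof}

\subsection{Proof of Part (iii)}

Suppose that $|K_t|=\re^{-o(t)}$ along a sequence $t\to\infty$. Let
$S:=K_{t-2R_0}\cap\Sigma$ and $m:=\lfloor t/(8R_0)\rfloor$. Then $S$ has measure
$\re^{-o(m)}$ in $\Sigma$. For large $t$ and $0\le i\le m$ we have
$g^iS\subset K_{t/2}$, so these sets approach $K_\partial$ uniformly.

\emph{Step 1: stopping times.} Extend $g|_{\cU}$ to a smooth, compactly
supported map of $\R^{2n}$, and let $G:=2\max\{1,\|Dg\|_\infty\}$. Fix an
integer $r\ge3$ with $2^r\ge G^{4C_2+1}$. For $\sigma:[0,1]^{n'}\to\R^{2n}$
write $[\sigma]:=\max_{1\le s\le r}\|D^s\sigma\|_\infty$. By the chain rule
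there is $\eps>0$ such that
\begin{equation}\label{eq:growth}
[\sigma]\le\eps\quad\Longrightarrow\quad[g\circ\sigma]\le G[\sigma].
\end{equation}
We take $\eps$ so small that $\cU$ contains the $2n'G\eps$-neighbourhood of
$K_\partial$ in $\Sigma$. Cover a neighbourhood of $K_\partial$ by finitely many
embedded cubes $\sigma:[0,1]^{n'}\to\cU$ with $[\sigma]\le\eps$. Along a
subsequence, one of them is such that $Y:=\sigma^{-1}(S)$ has Lebesgue measure
$\re^{-o(m)}$.

For a dyadic cube $I\subset[0,1]^{n'}$ of side $2^{-j}$, let $\theta_I$ be the
homothety from $[0,1]^{n'}$ onto $I$. Suppose that $I$ meets $Y$ and that
$j\le L:=\lfloor m/(2C_2)\rfloor$. Let $T(I)$ be the least $i$ such that
$[g^i\circ\sigma\circ\theta_I]>\eps$. For $i<T(I)$ with $i\le m$, the set
$g^i\sigma(I)$ lies in $\cU$, and $\|Dg^i\|\le C2^j$ on $\sigma(I)$. Since
$\sigma(I)$ contains a ball of radius $c2^{-j}$, Lemma~\ref{lem:stretch} gives
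\begin{equation}\label{eq:T}
T(I)\le C_2j+C<m
\end{equation}
for large $m$. Put $\sigma_I:=g^{T(I)}\circ\sigma\circ\theta_I$, so that
$[\sigma_I]\le G\eps$.

If $I'$ is a child of $I$ that meets $Y$, then $T(I')\ge T(I)$. By interpolation
there is $\eta>0$ such that $\|D\sigma_I\|_\infty<\eta$ forces all derivatives
of $\sigma_I$ of orders $1,\dots,r-1$ to be at most $2^{-r}\eps$. In that case
$[g^{T(I)}\circ\sigma\circ\theta_{I'}]\le2^{-r}G\eps$. By \eqref{eq:growth} and
the choice of $r$,
\begin{equation}\label{eq:slow}
\|D\sigma_I\|_\infty<\eta\quad\Longrightarrow\quad T(I')-T(I)\ge4C_2 .
\end{equation}

\emph{Step 2: a stationary limit.} Choose $y$ uniformly at random in $Y$. Let
$I_j$ be the dyadic cube of side $2^{-j}$ that contains $y$, and define
\[
\sigma_j:=\sigma_{I_j},\qquad y_j:=\theta_{I_j}^{-1}(y),\qquad
\vartheta_j:=\theta_{I_j}^{-1}\circ\theta_{I_{j+1}},\qquad
t_j:=T(I_{j+1})-T(I_j).
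\]
Each $\vartheta_j$ takes one of $2^{n'}$ values. Shift this sequence by an
independent index that is uniform in $\{0,\dots,L-1\}$. The maps $\sigma_j$ lie
in a compact subset of $C^2$, and $\sum_{j<L}t_j\le2C_2L$ by \eqref{eq:T}. Along
a further subsequence, the finite-dimensional distributions therefore converge
to those of a stationary process. We denote it again by
$(\sigma_j,y_j,\vartheta_j,t_j)_{j\ge0}$. Almost surely,
\begin{equation}\label{eq:process}
\sigma_{j+1}=g^{t_j}\circ\sigma_j\circ\vartheta_j,\qquad
y_j=\vartheta_j(y_{j+1}),\qquad z_j:=\sigma_j(y_j)\in K_\partial .
\end{equation}
Moreover $\mathbb E\,t_0\le2C_2$. By \eqref{eq:slow} and Markov's inequality,
applied before passing to the limit, $\|D\sigma_0\|_\infty\ge\eta$ with
probability at least $1/2$.

We claim that in the limit $y_0$ is uniform on $[0,1]^{n'}$ and independent of
$\sigma_0$. Before the shift, each value of $I_L$ has probability at most
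$2^{-n'L}\re^{o(L)}$. The Shannon entropy of $I_L$ is thus at least
$n'L\log2-o(L)$. The nonnegative numbers
$\Delta_j:=n'\log2-H(\vartheta_j\,|\,I_j)$ therefore have sum $o(L)$. Fix $p$.
The mean relative entropy, with respect to the uniform law, of the law of
$(\vartheta_j,\dots,\vartheta_{j+p-1})$ given $I_j$ equals
$\Delta_j+\dots+\Delta_{j+p-1}$. Its average over $j$ tends to zero. Since $I_j$
determines $\sigma_j$, Pinsker's inequality shows that in the limit
$(\vartheta_0,\dots,\vartheta_{p-1})$ is uniform and independent of $\sigma_0$.
These are the first $p$ dyadic digits of $y_0$, so the claim follows.

By the claim and \eqref{eq:process}, the whole image of $\sigma_0$ lies in
$K_\partial$ almost surely. With positive probability $\sigma_0$ is not
constant. This is a contradiction if $K_\partial$ is totally disconnected.

\emph{Step 3: the plane.} Let $n=2$. Since $z_1=g^{t_0}z_0$ has the same law as
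$z_0$, the formula
\[
\mu(Z):=\mathbb E\sum_{0\le i<t_0}1_Z(g^iz_0)
\]
defines a finite $g$-invariant measure on $K_\partial$. We use the following
consequence of Pesin's stable-manifold and absolute-continuity theorems
\cite{Pe}; see \cite[Parts I and II]{KS} for maps defined on an open subset of a
manifold.
\begin{quote}
There is an invariant set $\mathcal R$ of Lyapunov-regular points, of full
$\mu$-measure, with this property. Suppose that a $C^2$ curve contains a
positive-length set of points of $\mathcal R$ that have one positive and one
negative exponent, and at which the curve is not tangent to the stable
direction. Then the union of arbitrarily short local stable manifolds of these
points has positive area.
\end{quote}

For one of the two coordinate vectors $e$, the event
$\mathcal E:=\{v:=D\sigma_0(y_0)e\ne0\}$ has positive probability. With
$T_j:=t_0+\dots+t_{j-1}$, the relations \eqref{eq:process} give
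\[
Dg^{T_j}(z_0)\,v=2^j\,D\sigma_j(y_j)\,e .
\]
Almost surely on $\mathcal E$, we have $\limsup_j|D\sigma_j(y_j)e|>0$ by
Poincar\'e recurrence, and $T_j=O(j)$ by the ergodic theorem. Thus
$T_j\to\infty$, and $v$ has a positive upper Lyapunov exponent. In particular
$t_j\ge1$ for some $j$. The law of $z_j$ on the event $\{t_j\ge1\}$ is dominated
by $\mu$, so $z_0\in\mathcal R$ almost surely on $\mathcal E$. Since $g$
preserves area, the exponents at $z_0$ are opposite and nonzero, and $v$ is not
in the stable direction.

Since $y_0$ is uniform given $\sigma_0$, Fubini's theorem provides a value of
$\sigma_0$, and a segment parallel to $e$, whose image is a curve as in the
quoted statement. Forward orbits on short local stable manifolds stay in $\cU$,
so their points belong to $\Gamma$. Hence $|\Gamma|>0$, and $|K|>0$ by
\eqref{eq:Gamma}. This contradicts Corollary~\ref{cor:main}. \qed

\appendix
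\section{The Egorov estimate over one short step}\label{app:egorov}

\begin{proof}[Proof of Proposition~\ref{prop:egorov}]
The scales have been chosen so that
\[
\frac w\tau,\quad\frac{\tau^2}{h},\quad\frac{\tau h}{w^2},\quad
\frac{h}{w\delta},\quad\frac{\tau^2}{w},\quad\frac{w\tau}{h}
\qquad\text{are all }O(\delta).
\]
Using a cut-off in $\dist(y,\partial\Omega)/\tau$, write $F=F_1+F_2$ with
$0\le F_1,F_2\le1$. Here $F_1$ is supported in
$\{\dist(y,\partial\Omega)\ge2\tau\}$, with $\|\nabla_yF_1\|_{L^1}\le C/\delta$,
and $F_2$ is supported in $\{\dist(y,\partial\Omega)\le3\tau\}$. Recall that
$|\xi|\le1$ on the support of $F$.

\emph{The interior part.} The kernel of $p_z$ is
$\alpha\,\re^{\ri\xi\cdot(x-x')/h}$, where
$\alpha:=w^{-n}\psi(\frac{x-y}w)\psi(\frac{x'-y}w)$. Note that
$\nabla_y\alpha=-(\nabla_x+\nabla_{x'})\alpha$. When $\dist(y,\cO)>w$, a direct
computation therefore gives
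\[
\frac{\ri h}{2}[P,p_z]+\xi\cdot\nabla_yp_z=\nabla_y\cdot c_z ,
\]
where $c_z$ has kernel
$\frac{\ri h}2\big((\nabla_x-\nabla_{x'})\alpha\big)\re^{\ri\xi\cdot(x-x')/h}$.
The components of $c_z$ have rank at most two and trace norm $O(h/w)$. For
$0\le t\le\tau$, integration by parts in $y$ yields
\[
\frac{\mathrm d}{\mathrm dt}\,U(t)^*\Op(F_1\circ\Phi_{-t})U(t)
=-(2\pi h)^{-n}\int\nabla_yF_1(y,\xi)\cdot U(t)^*c_{(y+t\xi,\xi)}U(t)\rd y\rd\xi .
\]
The contribution of $F_1$ is thus at most $C\tau h/(w\delta)\le C\tau\delta$.

\emph{The boundary layer.} The support of $F_2$ has measure $O(\tau)$, and
$\Phi_\tau$ preserves measure. It suffices to show that
\begin{equation}\label{eq:packet}
U(\tau)p_zU(\tau)^*-p_{\Phi_\tau z}=O(\delta)\quad\text{in trace norm}
\end{equation}
for all $z$ in this support outside a set of measure $O(w)$.

Put the origin at the boundary point nearest to $y$, with $\nu=e_n$ there. In
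$B_{10\tau}$ the domain is $\{x_n>\gamma(x')\}$, where $\gamma=O(\tau^2)$,
$\nabla\gamma=O(\tau)$ and $\nabla^2\gamma=O(1)$. We discard the points with
$y_n<2w$ or $|y_n+\tau\xi_n|<2w$; they form a set of measure $O(w)$. On all of
$\R^n$, the function $v(t):=\re^{\ri t|\xi|^2/2h}\phi_{(y+t\xi,\xi)}$ satisfies
$\|(\ri\partial_t+\frac h2\Delta)v\|=O(h/w^2)$. For $x\in\Omega\cap B_{10\tau}$
let
\[
\widetilde v(t,x):=v\big(t,x',x_n-\gamma(x')\big)-v\big(t,x',\gamma(x')-x_n\big),
\]
and extend $\widetilde v$ by zero. For $0\le t\le\tau$ it lies in the domain of
$P$. The terms involving derivatives of $\gamma$ have size $O(\tau/h)$, so
$\|(\ri\partial_t-\frac h2P)\widetilde v\|=O(h/w^2+\tau/h)$. By Duhamel's
formula,
\[
U(\tau)\widetilde v(0)=\widetilde v(\tau)+O(\delta).
\]

At $t=0$ and at $t=\tau$, only one of the two terms in $\widetilde v$ is nonzero
on $\Omega$. Removing $\gamma$ from that term changes it by $O(\tau^2/h)$. Hence
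$\widetilde v(0)=\phi_z+O(\delta)$ and, up to a unimodular factor,
$\widetilde v(\tau)=\phi_{z^*}+O(\delta)$. Here $z^*$ is $(y+\tau\xi,\xi)$ if
$y_n+\tau\xi_n\ge2w$, and is the mirror image of that point in $\{x_n=0\}$ if
$y_n+\tau\xi_n\le-2w$.

In the first case $\Phi_\tau z=z^*$. In the second case
$\xi_n\le-4w/\tau$, and $w/\tau$ is much larger than $|\nabla\gamma|$, so the
ray reflects exactly once. The point of reflection has height $O(\tau^2)$, and
the normal there is $e_n+O(\tau)$. Thus $\Phi_\tau z$ differs from $z^*$ by
$O(\tau^2)$ in position and $O(\tau)$ in momentum. It follows that
$p_{\Phi_\tau z}-p_{z^*}$ has trace norm $O(\tau^2/w+w\tau/h)=O(\delta)$, which
proves \eqref{eq:packet}.
\end{proof}

\end{document}
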